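\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}
\newtheorem{Prop}{Proposition}
\newtheorem{Thm}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\G}{\mathcal{G}}

\title[Tri-hamiltonian Frobenius manifolds in all dimensions]{Tri-hamiltonian Frobenius manifolds in all dimensions and algebraic solutions of WDVV}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Romano constructed the semisimple tri-hamiltonian Frobenius manifolds of dimension four from Frobenius manifolds of dimension three. We extend the construction to dimensions $2k-1$ and $2k$ for every $k$, remove the assumption of semisimplicity, determine the exact range of the construction, and give the prepotential in closed form. We then show that an irreducible semisimple Frobenius manifold with non-resonant spectrum is algebraic if and only if its monodromy group is finite, and that every quasi-Coxeter class occurs. This proves Dubrovin's conjecture on algebraic Frobenius manifolds with degrees in $(0,1]$. The tri-hamiltonian ones exist only in dimensions $2$, $4$ and $8$, and the $A_3$ singularity leads to Pavlyk's solution, as Romano predicted.
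\end{abstract}

\maketitle

\section*{Introduction}

A Frobenius manifold (\cite{Dub2D}, \cite{DubP}) is the geometric form of a quasi-homogeneous solution $F(t^1,\dots,t^n)$ of the WDVV equations. Its tangent bundle carries a flat metric $\eta$, with connection $\nabla$, and a commutative associative product whose structure constants are the third derivatives of the \emph{prepotential} $F$. The unit $e=\partial/\partial t^1$ is flat, and homogeneity is expressed by an Euler vector field $E$ and a constant $d$, the charge. We write
$$
C_X=X\cdot,\qquad U=C_E,\qquad V=\frac{2-d}{2}-\nabla E ,
$$
and always assume that $V$ is diagonalizable. Its eigenvalues $\mu_1=-d/2,\mu_2,\dots,\mu_n$ form the \emph{spectrum}, and $t^\alpha$ has degree $d_\alpha=1+\mu_1-\mu_\alpha$.

\begin{Def}
Let $\mu\neq0$. A Frobenius manifold is \emph{tri-hamiltonian} if $V^2=\mu^2$. It is \emph{maximally degenerate} if $V^3=\mu^2V$ and $\ker V$ has rank one.
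\end{Def}

The dimension is even in the first case and odd in the second. In the first case $\eta^{-1}U^2$ is a third flat metric, compatible with $\eta$ and with the intersection form $g=\eta^{-1}U$ (\cite{PT}, \cite{Rom}). In dimension three, every Frobenius manifold with $V\neq0$ is maximally degenerate.

Romano \cite[Theorem 2]{Rom} used twisted periods of a semisimple 3-dimensional Frobenius manifold to write down the transition matrix of a 4-dimensional tri-hamiltonian one, and showed that all semisimple tri-hamiltonian manifolds of dimension four arise in this way. The prepotential is then found by quadratures. In his concluding remarks he pointed out that the underlying correspondence between solutions of the Darboux-Egoroff system should persist in higher dimension.

Our first goal is a version of this theorem that holds in every dimension and does not use canonical coordinates. As in \cite{Rom}, the correspondence does not see the choice of the unit, which Legendre-type transformations change. We therefore state it for \emph{Frobenius bundles} $(K,\nabla,\eta,C,U,V)$, which are the data above with the unit forgotten (Section 1.1). The construction is the following.
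\begin{itemize}
\item Start with a maximally degenerate Frobenius bundle over $N$, on the open set where $U$ is invertible. Let $\xi$ span $\ker V$, with $\eta(\xi,\xi)=1$.
\item Over $M=N\times\mathbb{C}$, with coordinate $\tau$ on the second factor, take the orthogonal sum $\hat K=K\oplus\mathcal{O}\varepsilon$, with $\hat\eta(\varepsilon,\varepsilon)=-1$. Extend $\nabla$ to a connection $D$ by $D\varepsilon=0$.
\item Define $W\varepsilon=\mu\xi$ and $Wx=Vx+\mu\,\eta(\xi,x)\,\varepsilon$ for $x\in K$.
\item Extend $R=U^{-1}$ and $L=U^{-1}C$ by zero on $\varepsilon$, and put
\begin{equation}\label{constr}
\hat\nabla=D+LW+WL,\qquad \hat C=d\tau-RL,\qquad \hat U=\tau+R .
\end{equation}
\end{itemize}

\begin{Thm}\label{T1}
Let $k\geq1$ and $\mu\neq0$.
\begin{itemize}
\item[(i)] If $\dim N=2k-1$, then $(\hat K,\hat\nabla,\hat\eta,\hat C,\hat U,W)$ is a tri-hamiltonian Frobenius bundle of dimension $2k$, and $\tau$ is a simple eigenvalue of $\hat U$. If $N$ is a Frobenius manifold, then so is $M$, near each of its points.
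\item[(ii)] Every germ of a tri-hamiltonian Frobenius bundle with a chosen simple eigenvalue of $\hat U$ is obtained in this way, from a unique germ $N$.
\item[(iii)] The condition on $\hat U$ cannot be dropped. In every even dimension there are tri-hamiltonian Frobenius manifolds that are not obtained in this way near any point.
\end{itemize}
\end{Thm}

Let $N$ be a Frobenius manifold. For $\kappa=\pm\mu$, denote by $\mathcal{P}_\kappa$ the space of its twisted periods with parameter $\nu=1/2-\kappa$. They determine the prepotential of $M$ with no further integration.

\begin{Thm}\label{T2}
The flat sections of $\hat K$ on which $W=\kappa$ are exactly the sections $(W+\kappa)\grad p$ with $p\in\mathcal{P}_\kappa$. Choose $p_\alpha\in\mathcal{P}_{\mu_\alpha}$, $\mu_\alpha=\pm\mu$, giving a basis of flat sections whose first element serves as the unit of $M$. Put
\begin{align*}
\hat\eta_{\alpha\beta}&=(\mu_\alpha-\mu_\beta)\,\eta\big(\grad p_\alpha,(V+\mu_\beta)\grad p_\beta\big),\\
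\Omega_{\alpha\beta}&=\tau\hat\eta_{\alpha\beta}+g(d\,\partial_ep_\alpha,\,d\,\partial_ep_\beta),\qquad E^\alpha=\sum_\beta\hat\eta^{\alpha\beta}\Omega_{1\beta}.
\end{align*}
The matrix $\hat\eta_{\alpha\beta}$ is constant and is the metric of $M$. If $\mu_1\notin\{\frac12,-\frac12,-1,-\frac32\}$, the flat coordinates and the prepotential of $M$ are
\begin{equation}\label{closed}
t^\alpha=\frac{E^\alpha}{1+\mu_1-\mu_\alpha},\qquad
F=\frac1{3+2\mu_1}\sum_{\alpha,\beta}\frac{E^\alpha E^\beta\,\Omega_{\alpha\beta}}{(1+\mu_\alpha+\mu_\beta)(2+\mu_1+\mu_\alpha)} .
\end{equation}
\end{Thm}

Our second goal is to decide when $F$ is algebraic. Romano found that it is so when $N$ is the $A_3$ singularity, and suggested that $M$ is then the manifold discovered by Pavlyk \cite{Pav}. This is an instance of a general problem. Dubrovin conjectured that irreducible semisimple algebraic Frobenius manifolds with positive degrees correspond to quasi-Coxeter (or primitive) conjugacy classes in finite Coxeter groups; see \cite{Din2} and \cite[Section 2.3]{Sek}, whose normalization $0<d_\alpha\leq1$ we adopt. An element of a real reflection group of rank $n$ is \emph{quasi-Coxeter} if it is a product of $n$ reflections that generate the group. We call a spectrum \emph{non-resonant} if no two of its elements differ by a non-zero integer.

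\begin{Thm}\label{T3}
For an irreducible semisimple Frobenius manifold with non-resonant spectrum, the following are equivalent:
\begin{itemize}
\item[(a)] the prepotential is algebraic;
\item[(b)] the $\mu_\alpha$ are rational, and the corresponding solution $V(u)$ of the Darboux-Egoroff system is algebraic;
\item[(c)] the monodromy group $\G$ is finite.
\end{itemize}
Fix a non-resonant spectrum, symmetric under $\mu_\alpha\mapsto-\mu_\alpha$. Up to analytic continuation and Legendre-type transformations, such manifolds correspond bijectively to the isometry classes of pairs $(\G,c)$, where $\G$ is an irreducible finite real reflection group and $c\in\G$ is a quasi-Coxeter element with eigenvalues $-e^{2\pi i\mu_\alpha}$. In particular, every quasi-Coxeter class is realized by exactly one such manifold with $0<d_\alpha\leq1$, up to the same equivalence, and there are no others with these degrees.
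\end{Thm}

Dimension three is due to Dubrovin and Mazzocco \cite{DM}, and the polynomial case to Hertling \cite{Her}. Finite braid group orbits of Stokes matrices were classified by Stefanov \cite{Ste}; see also Michel \cite{Mic} for positive definite forms, and \cite{BGRW} for the orbits inside a finite Coxeter group. The passage from a conjugacy class to an algebraic manifold had been carried out for particular classes (\cite{Pav}, \cite{Din1}, \cite{Din2}, \cite{Sek}; see also \cite{FVW}, \cite{DLM}). Our contribution to Theorem \ref{T3} is this passage in general.

\begin{Thm}\label{T4}
Let $2\mu\notin\mathbb{Z}$, and let $N$ be irreducible and semisimple. Then $M$ is algebraic if and only if $N$ is. In dimension two this happens exactly when $\mu$ is rational. In higher dimension the irreducible semisimple algebraic tri-hamiltonian manifolds are those of the following table, one for each row and each allowed value of $|\mu|$, up to the equivalence of Theorem \ref{T3}.
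$$
\begin{array}{c|c|c|c}
\dim M&\mu \bmod \mathbb{Z}&\text{type of }M&\text{type of }N\\ \hline
4&\pm1/4&D_4(a_1)&A_3\\
4&\pm1/3&F_4(a_1)&B_3\\
4&\pm1/3&H_4&H_3\\
4&\pm1/5&H_4&H_3\\
4&\pm2/5&H_4&H_3\\
8&\pm1/3&E_8(a_8)&E_7(a_4)
\end{array}
$$
\end{Thm}

The first row confirms Romano's prediction (Corollary \ref{Pavlyk}). Sekiguchi \cite[Section 2.4]{Sek} lists the first, second and fifth rows as expected correspondences, and refers to a separate study of these three cases which we have not seen.

Section 1 collects the background. Section 2 proves Theorem \ref{T1}(i), (ii) and Theorem \ref{T2}, and Section 3 proves Theorems \ref{T3} and \ref{T4}. Section 4 contains examples, including those needed for Theorem \ref{T1}(iii).

\section{Preliminaries}

\subsection{Frobenius bundles}

\begin{Def}
A \emph{Frobenius bundle} over a complex manifold $B$ consists of a holomorphic vector bundle $K$, a flat connection $\nabla$, a flat non-degenerate symmetric form $\eta$, a 1-form $C$ with values in symmetric endomorphisms, a symmetric endomorphism $U$ and a skew-symmetric endomorphism $V$, such that
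\begin{equation}\label{axioms}
C\wedge C=0,\quad [C,U]=0,\quad d^\nabla C=0,\quad \nabla V=0,\quad \nabla U=C+[C,V].
\end{equation}
Each fibre must contain a \emph{primitive} vector $\zeta$, that is, one for which $X\mapsto C_X\zeta$ is an isomorphism $T_bB\to K_b$.
\end{Def}

Apart from the last condition, this is the Frobenius type structure of \cite{HerTT}. An operator commuting with all $C_X$ is determined by its value on $\zeta$, so there are unique vector fields $e,E$ with $C_e=1$ and $C_E=U$.

The tangent bundle of a Frobenius manifold is a Frobenius bundle, and its primitive vectors are the invertible ones. Conversely, a flat primitive section $\zeta$ with $V\zeta=\mu_1\zeta$ identifies $K$ with $TB$ and makes $B$ a Frobenius manifold with unit $\zeta$ and charge $-2\mu_1$ (\cite{HerTT}, \cite[Chapter VII]{Sab}). Changing $\zeta$ is a Legendre-type transformation \cite[Appendix B]{Dub2D}. The next lemma is a standard consequence of homogeneity.

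\begin{Lemma}\label{Euler}
Let $\psi_1,\dots,\psi_n$ be a flat basis with $V\psi_\alpha=\mu_\alpha\psi_\alpha$ and $\psi_1$ primitive. Put $\Omega_{\alpha\beta}=\eta(U\psi_\alpha,\psi_\beta)$ and $E^\alpha=\sum_\beta\eta^{\alpha\beta}\Omega_{1\beta}$. If no denominator in \eqref{closed} vanishes, then \eqref{closed} gives flat coordinates and a prepotential of the Frobenius manifold with unit $\psi_1$.
\end{Lemma}

\begin{proof}
The last equation in \eqref{axioms} gives
$$
d\Omega_{\alpha\beta}=(1+\mu_\alpha+\mu_\beta)\,\eta(C\psi_\alpha,\psi_\beta).
$$
Taking $\alpha=1$ shows that the $t^\alpha$ are flat coordinates, and the $E^\alpha=d_\alpha t^\alpha$ are the components of $E$. In general the formula says that $f_{\alpha\beta}=\Omega_{\alpha\beta}/(1+\mu_\alpha+\mu_\beta)$ has the structure constants $c_{\alpha\beta\gamma}$ as its derivatives. Contracting it with $E$ shows that $f_{\alpha\beta}$ is homogeneous of degree $1+\mu_\alpha+\mu_\beta$. Hence $f_\alpha=\sum_\beta E^\beta f_{\alpha\beta}/(2+\mu_1+\mu_\alpha)$ satisfies $\partial_\beta f_\alpha=f_{\alpha\beta}$, and $F=\sum_\alpha E^\alpha f_\alpha/(3+2\mu_1)$ satisfies $\partial_\alpha F=f_\alpha$.
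\end{proof}

A function $p$ on a Frobenius manifold is a \emph{twisted period} with parameter $\nu$ if
\begin{equation}\label{twisted}
U\,\nabla\grad p=C\big(\nu-\tfrac12-V\big)\grad p .
\end{equation}
Where $U$ is invertible, the gradients of twisted periods form a local system of rank $n$ \cite[Section 3]{DubA}.

\subsection{Semisimplicity and Stokes matrices}

A Frobenius bundle is \emph{semisimple} if $U$ has distinct eigenvalues $u_1,\dots,u_n$ at a generic point. These are the canonical coordinates. In an orthonormal frame of eigenvectors one has $C=dU$ and $\nabla=d-\omega$, where $\omega_{ij}=V_{ij}\,d\log(u_i-u_j)$. The axioms reduce to the Darboux-Egoroff system $dV=[\omega,V]$. The \emph{transition matrix} $\Psi=(\psi_{i\alpha})$ expresses a flat eigenbasis of $V$ in this frame. Its $\alpha$-th column is homogeneous of degree $\mu_\alpha$.

The bundle is \emph{irreducible} if $V(u)$ is not block-diagonal for any partition of the indices. In that case the equations $\partial_j\psi_i=V_{ij}\psi_j/(u_j-u_i)$ show that no component of a non-zero flat section vanishes identically. So every flat eigenvector of $V$ can serve as a unit near a generic point.

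Assume now that the spectrum is non-resonant. As it is symmetric, $\mu_\alpha+\mu_\beta$ is never a non-zero integer, so Lemma \ref{Euler} applies. The system
\begin{equation}\label{irr}
\partial_zY=(U+V/z)\,Y
\end{equation}
has Stokes matrices $S$ and $S^t$, with $S$ upper unitriangular and locally constant in $u$. Let $\beta_1,\dots,\beta_n$ be a basis of $\mathbb{C}^n$, equipped with the bilinear form whose Gram matrix is $P=S+S^t$. Put $s_i(x)=x-(x,\beta_i)\beta_i$. The \emph{monodromy group} $\G$ is generated by the $s_i$, and
\begin{equation}\label{cox}
c=s_1\cdots s_n=-S^{-1}S^t,\qquad \det(1-c)=\det P .
\end{equation}
We use three facts from \cite[Lectures 4 and 5]{DubP}.
\begin{itemize}
\item[(S1)] The matrix $S^{-1}S^t$ is conjugate to $e^{2\pi iV}$; in particular $\det P\neq0$. Moreover $V(u)$ is determined by $S$ and the spectrum. (By non-resonance, the remaining monodromy datum is determined by $S$ up to a factor commuting with $\hat\mu=\operatorname{diag}(\mu_\alpha)$, which does not affect $V(u)$.)
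\item[(S2)] The solution $V(u)$ is meromorphic on the universal cover of the configuration space. Analytic continuation changes $S$ by the Hurwitz action of the braid group, generated by $(\beta_i,\beta_{i+1})\mapsto(s_i\beta_{i+1},\beta_i)$. Changes of sign in the frame change the signs of the $\beta_i$.
\item[(S3)] Let $\Pi_i$ be the $i$-th diagonal matrix unit. The Fuchsian system
\begin{equation}\label{fuchs}
d\chi=-\sum_i\Psi^{-1}\Pi_i\Psi\,\big(\tfrac12+\hat\mu\big)\,\chi\;d\log(\lambda-u_i)
\end{equation}
is integrable in $(u,\lambda)$. In a suitable basis of solutions, its monodromy matrices around the points $\lambda=u_i$ are the reflections $s_i$.
\end{itemize}
If $S$ commutes with a diagonal matrix $J$ of signs, then $JVJ=V$ by (S1). Hence $V$ is irreducible if and only if $\G$ is.

\section{Tri-hamiltonian structures in dimension $2k$}

\subsection{A change of connection}

Both directions of the correspondence rest on one computation.

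\begin{Lemma}\label{key}
Let $\hat K$ be a vector bundle with a non-degenerate symmetric form $\hat\eta$. Let $W$ be a skew-symmetric endomorphism with $W^2=\mu^2$, let $R$ be a symmetric endomorphism, and let $L$ be a 1-form with symmetric values such that $L\wedge L=0$ and $[L,R]=0$. Let $D$ and $\hat\nabla=D+LW+WL$ be connections. Then $D\hat\eta=\hat\nabla\hat\eta$, $DW=\hat\nabla W$, and
\begin{align}
\mathcal{A}&:=\hat\nabla R+RL+[RL,W]=DR+RL+LWR-RWL,\label{A}\\
\mathcal{B}&:=d^{\hat\nabla}L-LW\wedge L=d^DL+LW\wedge L.\label{B}
\end{align}
If $DW=0$ and $\mathcal{B}=0$, the two connections have the same curvature.
\end{Lemma}

\begin{proof}
The form $A=LW+WL$ is skew-symmetric, and it commutes with $W$ because $W^2$ is scalar. Equation \eqref{A} follows by expanding $\hat\nabla R=DR+[A,R]$. Put $\Theta=LW\wedge L$. Since $L\wedge L=0$, we have $A\wedge L=L\wedge A=\Theta$, which gives \eqref{B}. Finally,
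$$
A\wedge A=\Theta W+\mu^2L\wedge L+W\Theta=\Theta W+W\Theta .
$$
If $DW=0$ and $\mathcal{B}=0$, then $d^DA=-\Theta W-W\Theta$, so $d^DA+A\wedge A=0$.
\end{proof}

For a function $\tau$, put $\hat U=\tau+R$ and $\hat C=d\tau-RL$. The first expressions for $\mathcal{A}$ and $\mathcal{B}$ give
\begin{equation}\label{dictM}
\hat\nabla\hat U-\hat C-[\hat C,W]=\mathcal{A},\qquad d^{\hat\nabla}\hat C=-R\mathcal{B}\quad\text{if }\mathcal{A}=0 .
\end{equation}
Suppose also that $\hat K=K\oplus\mathcal{O}\varepsilon$ is an orthogonal sum, that $D\hat\eta=0$ and $D\varepsilon=0$, that $R$ and $L$ vanish on $\varepsilon$, and that $R$ is invertible on $K$. On $K$, put $\nabla=D$, $U=R^{-1}$, $C=UL$, and let $V$ be the $K$-block of $W$. The second expressions show that $\mathcal{A}$ and $\mathcal{B}$ take values in $\End K$, and that
\begin{equation}\label{dictN}
\nabla U-C-[C,V]=-U\mathcal{A}U,\qquad d^\nabla C=U\mathcal{B}\quad\text{if }\mathcal{A}=0 .
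\end{equation}
In this situation $\zeta+a\varepsilon$, with $\zeta\in K$, is mapped by $\hat C$ to
\begin{equation}\label{prim}
(\zeta+a\varepsilon)\,d\tau-U^{-2}C\zeta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
The kernel of $V$ is orthogonal to the other eigenspaces, so $\xi$ exists, and it is flat. The operator $W$ is skew-symmetric and $D$-flat. It exchanges $\xi$ and $\varepsilon$ up to the factor $\mu$, and equals $V$ on their orthogonal complement. Thus $W^2=\mu^2$. By \eqref{dictN}, $\mathcal{A}=\mathcal{B}=0$. Lemma \ref{key} and \eqref{dictM} show that $\hat\nabla$ is flat, preserves $\hat\eta$, and satisfies \eqref{axioms}.

By \eqref{prim}, the vector $\zeta+a\varepsilon$ is primitive exactly when $\zeta$ is primitive and $a\neq0$. The eigenvalue $\tau$ is simple because $R$ is invertible on $K$.

Suppose $N$ has a unit $e$. Replacing $(\mu,\xi)$ by $(-\mu,-\xi)$ does not change $W$, so we may assume that $Ve=0$ or $Ve=\mu e$. Fix a point. In the first case take the vector $\xi+\varepsilon$, and in the second take $e+a(\xi+\varepsilon)$ with $a\neq0$ small. This is a primitive eigenvector of $W$, and its flat extension is a unit.
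\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Let $\tau$ be the chosen eigenvalue. As it is simple and $\hat U$ is symmetric, it has an eigenvector $\varepsilon$ with $\hat\eta(\varepsilon,\varepsilon)=-1$. Put $K=\varepsilon^\perp$ and $R=\hat U-\tau$, which is invertible on $K$. The form $\hat C$ commutes with $\hat U$, so it preserves $K$ and the line of $\varepsilon$. Evaluating $\hat\nabla\hat U=\hat C+[\hat C,W]$ on $\varepsilon$ and pairing with $\varepsilon$ gives $\hat C\varepsilon=d\tau\,\varepsilon$. Hence $\hat C=d\tau-RL$ for a unique $L$ with values in $\End K$, and the hypotheses of Lemma \ref{key} hold with $D=\hat\nabla-LW-WL$.

By \eqref{dictM}, $\mathcal{A}=0$ and $R\mathcal{B}=0$. The second expression in \eqref{A} gives
$$
0=\mathcal{A}\varepsilon=(DR)\varepsilon=-R\,D\varepsilon .
$$
So $D\varepsilon$ is proportional to $\varepsilon$, and it vanishes because $D$ preserves $\hat\eta$. Therefore $\mathcal{B}$ takes values in $\End K$, and $\mathcal{B}=0$. By Lemma \ref{key}, $D$ is flat and $DW=0$. By \eqref{dictN}, the data $(K,\nabla,\eta,C,U,V)$ satisfy \eqref{axioms} over $M$.

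The vector $\xi=W\varepsilon/\mu$ lies in $K$ and satisfies $\eta(\xi,\xi)=1$ and $W\xi=\mu\varepsilon$. It follows that $V^3=\mu^2V$, that $\xi$ spans $\ker V$, and that $W$ has the form prescribed in the Introduction.

Let $\hat e$ be the vector field with $\hat C_{\hat e}=1$. Then $\hat e(\tau)=1$ and $C_{\hat e}=0$. In a $\nabla$-flat frame $C$ is closed, so it is invariant under $\hat e$. So is $U$, by \eqref{axioms}. Hence the data descend to the local space $N$ of orbits of $\hat e$, and $\tau$ identifies $M$ locally with $N\times\mathbb{C}$. By \eqref{prim}, the $K$-component of a primitive vector of $\hat K$ is primitive for $N$.

All these definitions are forced by \eqref{constr}, apart from the common sign of $\varepsilon$ and $\xi$. This proves uniqueness.
\end{proof}

\subsection{The prepotential}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $p\in\mathcal{P}_\kappa$, $\varphi=\grad p$ and $\psi=(W+\kappa)\varphi$. Then $W\psi=\kappa\psi$. Equation \eqref{twisted} reads $D\varphi=-L(V+\kappa)\varphi=-L\psi$, so
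$$
\hat\nabla\psi=(W+\kappa)(D\varphi+L\psi)=0 .
$$
At any point $\varphi$ can take an arbitrary value in $K$, and the kernel of $W+\kappa$ on $K$ is $\ker(V+\kappa)$, of dimension $k-1$. So the sections $\psi$ fill a space of dimension $k$, which is the whole eigenspace.

Skew-symmetry of $W$ and $W^2=\mu^2$ give
$$
\hat\eta(\psi_\alpha,\psi_\beta)=\hat\eta\big(\varphi_\alpha,(\mu_\alpha-W)(W+\mu_\beta)\varphi_\beta\big)=\hat\eta_{\alpha\beta}.
$$
Contracting \eqref{twisted} with $e$ shows that the $K$-component of $\psi$ is
$$
(V+\kappa)\varphi=-U\grad\partial_ep .
$$
Therefore
$$
\hat\eta(\hat U\psi_\alpha,\psi_\beta)=\tau\hat\eta_{\alpha\beta}+\eta(U\grad\partial_ep_\alpha,\grad\partial_ep_\beta)=\Omega_{\alpha\beta},
$$
and Lemma \ref{Euler} finishes the proof.
\end{proof}

The proof also shows that $p_1$ gives a unit exactly when $\grad\partial_ep_1$ is invertible and $\partial_\xi p_1\neq0$. For the four excluded values of $\mu_1$, the structure constants are still given by $\hat\eta(\hat C\psi_\alpha,\psi_\beta)$, but quadratures may be needed.

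\subsection{The semisimple case}

The manifold $M$ is semisimple if and only if $N$ is, and the canonical coordinates are related by
\begin{equation}\label{mobius}
v_i=\tau+1/u_i\quad(i<2k),\qquad v_{2k}=\tau .
\end{equation}
In an orthonormal eigenframe, $W(v)$ is the matrix $V(u)$ bordered by the vector $\pm i\mu\,\xi(u)$. A block decomposition of $W$ has blocks of even size, so it induces one of $V$. Conversely, a block decomposition of $V$ extends to $W$, because $\xi$ lies in a single block. Thus $M$ is irreducible if and only if $N$ is, and both are then Frobenius manifolds near a generic point.

\begin{Rem}
For $k=2$, the ratio $(u_3-u_1)/(u_2-u_1)$ becomes a cross-ratio of $v_1,\dots,v_4$, and $W$ is the matrix of \cite[Proposition 2]{Rom}. So we recover Romano's correspondence. The idea of moving one canonical coordinate to infinity by a M\"obius transformation is his.
\end{Rem}

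\section{Algebraic prepotentials}

\subsection{Quasi-Coxeter classes}

Throughout this subsection the spectrum is non-resonant. The first proposition is contained in the main result of \cite{Ste}. We include a short proof, which adapts the determinant argument of \cite{Mic}.

\begin{Prop}\label{orbit}
Suppose that the braid group orbit of $S$ is finite, that $\det P\neq0$, and that the eigenvalues of $c$ are roots of unity. Then $P$ is real and positive definite, and $\G$ is finite.
\end{Prop}

\begin{proof}
Let $I\subset\{1,\dots,n\}$ have $m$ elements. Hurwitz moves bring the $\beta_i$, $i\in I$, to the first $m$ places without changing them or $c$. So assume $I=\{1,\dots,m\}$. Let $H$ be the span of these vectors, and let $c'=s_1\cdots s_m$, which preserves $H$.

The full twist of the first $m$ strands applies $c'$ to $\beta_1,\dots,\beta_m$, up to signs, and fixes the other $\beta_j$. As the orbit is finite, there is $r\geq1$ such that $(c'^rx,\beta_j)=(x,\beta_j)$ for all $x\in H$ and $j>m$. So $s_{m+1},\dots,s_n$ fix $(c'^r-1)H$ pointwise, and $c=c'$ on this subspace. Thus each eigenvalue $\zeta$ of $c'|_H$ either satisfies $\zeta^r=1$ or is an eigenvalue of $c$. In both cases it is a root of unity.

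By \eqref{cox}, applied to the principal submatrix $S_I$, the operator $c'|_H=-S_I^{-1}S_I^t$ is conjugate to its inverse, and
$$
\det P_I=\prod_\zeta(1-\zeta)\geq0 .
$$
For $m=2$ this gives $S_{ij}^2=2+\zeta+\zeta^{-1}$, so $S_{ij}$ is a real algebraic integer. All principal minors of $P$ are non-negative and $\det P\neq0$, so $P$ is positive definite.

The hypotheses are invariant under automorphisms of $\mathbb{C}$, so every conjugate of $P$ is also positive definite. The matrix entries of the elements of $\G$ are therefore integers of a fixed number field, with all their conjugates bounded. There are only finitely many such integers.
\end{proof}

That finite monodromy leads to algebraic isomonodromic deformations is a known principle (\cite{Boa}, \cite{Cou}). We need it for the transition matrix itself.

\begin{Prop}\label{alg}
If $\G$ is finite, then $\Psi$ is an algebraic function of $u$.
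\end{Prop}

\begin{proof}
Since $c$ has finite order, the $\mu_\alpha$ are rational. Let $X$ be the space of $n$-tuples of distinct complex numbers, and let $Y=\{(u,\lambda):\lambda\neq u_i\}\subset X\times\mathbb{C}$. The fibration $Y\to X$ has the continuous section $\lambda=1+\sum|u_i|$. So $\pi_1(Y)=\Gamma\rtimes\pi_1(X)$, where $\Gamma$ is the fundamental group of a fibre.

Let $\rho:\Gamma\to\G$ be the monodromy of \eqref{fuchs}. The set $\operatorname{Hom}(\Gamma,\G)$ is finite, so the stabilizer of $\rho$ in $\pi_1(X)$ defines a finite algebraic cover $X'\to X$. Extend $\rho$ trivially on $\pi_1(X')$. This gives a local system with finite monodromy on $Y\times_XX'$.

The exponents of \eqref{fuchs} are $-1/2$ and $0$ along $\lambda=u_i$, and $1/2+\mu_\alpha$ along $\lambda=\infty$. Along each divisor, no two of them differ by a non-zero integer. By \cite{Del}, the local system comes from a unique logarithmic connection with these exponents, on an algebraic bundle $\mathcal{E}$ over $X'\times\mathbb{P}^1$. Its horizontal sections are algebraic, since it has finite monodromy and regular singularities.

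Over a small ball in $X'$, uniqueness identifies $\mathcal{E}$ with the trivial bundle carrying \eqref{fuchs}. Let $f_1,\dots,f_n$ be its constant frame. We claim that this frame is algebraic. By non-resonance there are horizontal sections
$$
\chi_\alpha=\lambda^{-1/2-\mu_\alpha}\big(f_\alpha+O(1/\lambda)\big).
$$
As $\mu_\alpha$ is rational, the restriction of $f_\alpha$ to $\lambda=\infty$ is algebraic. The bundle $\mathcal{E}$ is trivial on $\{u\}\times\mathbb{P}^1$ for $u$ in a Zariski open set containing the ball. Over this set, restriction to $\lambda=\infty$ is an algebraic isomorphism from the direct image of $\mathcal{E}$ on $X'$ to $\mathcal{E}|_{\lambda=\infty}$. The claim follows.

The residues in \eqref{fuchs} are therefore algebraic in $u$. Since $\frac12+\hat\mu$ is invertible and $\Psi^{-1}=\eta^{-1}\Psi^t$, so are all the products $\psi_{i\alpha}\psi_{i\beta}$.
\end{proof}

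It remains to show that a given Stokes matrix occurs at all. The Riemann-Hilbert problem need not be solvable at a given point $u$, but the symmetry of the Stokes data prevents it from failing everywhere.

\begin{Prop}\label{exist}
Let $\mu_1,\dots,\mu_n$ be symmetric and non-resonant. Let $S$ be upper unitriangular, with $S^{-1}S^t$ conjugate to $e^{2\pi i\hat\mu}$. Then there is a semisimple Frobenius bundle with this spectrum and with Stokes matrix $S$.
\end{Prop}

\begin{proof}
Let $B$ be a small ball in the configuration space. By the Malgrange-Sibuya theorem with parameters (\cite{Mal}, \cite[Chapter II]{Sab}), there is a holomorphic bundle $\mathcal{E}$ on $B\times(\mathbb{P}^1\setminus\{0\})$ with the following structure. It has a flat connection $\nabla$ with a pole along $z=\infty$, it is formally isomorphic there to $d-d(zU)$, and its Stokes matrices are $S$ and $S^t$.

Declare the two sectorial bases of solutions, one evaluated at $z$ and the other at $-z$, to be dual to each other. This is consistent on the overlaps because the Stokes matrices are transposes of one another. We obtain a flat non-degenerate pairing $\langle f(-z),h(z)\rangle$, which at $z=\infty$ is the standard scalar product of the formal model.

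Extend $\mathcal{E}$ across $z=0$ by the frame $z^{-\mu_\alpha}a_\alpha$, where the $a_\alpha$ are horizontal sections with monodromy $e^{2\pi i\mu_\alpha}$. The pairing of $a_\alpha$ with $a_\beta$ vanishes unless $\mu_\alpha+\mu_\beta\in\mathbb{Z}$, which means $\mu_\alpha+\mu_\beta=0$. So the pairing stays holomorphic and non-degenerate at $z=0$. In particular $\mathcal{E}$ has degree zero on each line $\{u\}\times\mathbb{P}^1$.

Suppose that $\mathcal{E}$ is non-trivial on every line. Then on each line it has a non-zero section vanishing at $z=0$. Let $m\geq1$ be the highest order of such vanishing for generic $u$. After shrinking $B$, choose a holomorphic family $f$ of non-zero sections vanishing to order $m$. Its value $(f_1,\dots,f_n)$ at $z=\infty$ is non-zero, since otherwise $zf$ would be a section vanishing to order $m+1$.

The derivative $\nabla_{\partial/\partial u_i}f$ also vanishes at $z=0$, and equals $-z\Pi_if(\infty)+O(1)$ at infinity. Hence
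$$
\big\langle f(-z),\nabla_{\partial/\partial u_i}f(z)\big\rangle
$$
is an entire function of $z$, with a zero of order at least two at the origin, and equal to $-zf_i^2+O(1)$ at infinity. It must vanish. So $f_i=0$ for every $i$, a contradiction.

Thus $\mathcal{E}$ is trivial over an open subset of $B$. Take the global frame that agrees at $z=\infty$ with the frame of the formal model. In it the pairing is the standard scalar product, and the connection is
$$
d-(U+V/z)\,dz-z\,dU-\omega ,
$$
with $V$ and $\omega$ independent of $z$ and skew-symmetric. Flatness gives $[U,\omega]=[dU,V]$ and $dV=[\omega,V]$, which is the Darboux-Egoroff system. The spectrum and the Stokes matrix are the required ones by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
If $F$ is algebraic, the eigenvalues $u_i$ are algebraic in $t$. Then $t$, and with it $\Psi$, is algebraic in $u$. Hence $V=\Psi\hat\mu\Psi^{-1}$ is algebraic, and the degrees $\mu_\alpha$ of the columns of $\Psi$ are rational. So (a) implies (b).

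An algebraic $V$ has finitely many branches, so the orbit of $S$ is finite by (S2). Thus (b) implies (c), by (S1) and Proposition \ref{orbit}.

If $\G$ is finite, then $\Omega_{\alpha\beta}=\sum_iu_i\psi_{i\alpha}\psi_{i\beta}$ is algebraic by Proposition \ref{alg}. By Lemma \ref{Euler}, $t$ and $F$ are algebraic in $u$, for any choice of the unit. So (c) implies (a).

Under these conditions $\G$ is an irreducible finite real reflection group, and $c$ is quasi-Coxeter. The Hurwitz action is transitive on the factorizations of a quasi-Coxeter element into $n$ reflections \cite[Theorem 1.1]{BGRW}. So the pair $(\G,c)$ determines $S$ up to braids and signs. By (S1) and (S2), it determines $V(u)$ up to analytic continuation and a change of frame. Conversely, given $(\G,c)$, write $c$ as a product of $n$ generating reflections. The Gram matrix of their roots, normalized to square length $2$, defines $S$, and Proposition \ref{exist} provides the manifold.

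Finally, $0<d_\alpha\leq1$ for all $\alpha$ means that the spectrum lies in $(-\frac12,\frac12)$ and that $\mu_1$ is its least element. Such a spectrum is non-resonant. A quasi-Coxeter element has no eigenvalue $1$, by \eqref{cox}, so it determines exactly one spectrum of this kind. By irreducibility, any flat eigenvector for the least eigenvalue is a unit.
\end{proof}

\subsection{The tri-hamiltonian case}

\begin{proof}[Proof of Theorem \ref{T4}]
Both spectra are non-resonant. By Section 2.3, $W(v)$ is algebraic if and only if $V(u)$ is. The first two assertions follow from condition (b) of Theorem \ref{T3}.

Let $k\geq2$. We must find the quasi-Coxeter elements in rank $n=2k$ whose only eigenvalues are $\zeta=-e^{2\pi i\mu}$ and $\bar\zeta$. Let $m\geq3$ be the order of $\zeta$. We use two results of Springer \cite[Theorems 3.4 and 4.2]{Spr}. The largest dimension of a $\zeta$-eigenspace of an element of $\G$ is the number of degrees of $\G$ divisible by $m$. Two elements whose $\zeta$-eigenspaces lie in no reflecting hyperplane are conjugate.

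Let $\delta(\G)$ be the Gram determinant of the simple roots, normalized to square length $2$. Up to units in the ring of algebraic integers, its values are
$$
\begin{array}{c|cccccccccc}
\G&A_n&B_n&D_n&E_6&E_7&E_8&F_4&H_3&H_4&I_2(l)\\ \hline
\delta&n+1&2&4&3&2&1&1&2&1&4\sin^2(\pi/l)
\end{array}
$$
If $n$ reflections generate $\G$, every reflection is conjugate to one of them. So their roots span the same module over the algebraic integers as the simple roots. By \eqref{cox},
\begin{equation}\label{det}
|1-\zeta|^{2k}=\det(1-c)=\delta(\G)\cdot(\text{unit}).
\end{equation}
For a Weyl group, $m$ is $3$, $4$ or $6$, and the left side is $3^k$, $2^k$ or $1$. This leaves $(\G,m)=(D_4,4)$, $(F_4,6)$ and $(E_8,6)$. For $H_4$, the number $1-\zeta$ is a unit, so $m$ is not a prime power. As $m$ divides two of the degrees $2,12,20,30$, it is $6$ or $10$. The value $10$ allows two pairs $\{\zeta,\bar\zeta\}$.

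Conversely, in each of these six cases $m$ divides $k$ of the degrees, so an element $c$ with the required eigenvalues exists. A reflecting hyperplane containing its $\zeta$-eigenspace would also contain the conjugate eigenspace, which is impossible. So $c$ is unique up to conjugacy. It has no fixed vector, so it is a product of $n$ reflections with independent roots \cite{Car}. They generate a subgroup $\G'$ of rank $n$, and $\delta(\G')=\delta(\G)\cdot(\text{unit})$ by \eqref{det}.

For $\G=D_4$ this forces $\G'=\G$, since no other simply laced group of rank four has $\delta=4$. In the other cases $\delta(\G')$ is a unit. The components of $\G'$ are then of type $E_8$, $F_4$, $H_4$, or $I_2(l)$ with $l$ not a prime power. A product of two distinct reflections has order in $\{2,3\}$ for $E_8$, in $\{2,3,4\}$ for $F_4$, and in $\{2,3,5\}$ for $H_4$. This again forces $\G'=\G$. So $c$ is quasi-Coxeter, and Theorem \ref{T3} gives the first three columns of the table.

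The five quasi-Coxeter classes of $A_3$, $B_3$ and $H_3$ \cite{DM}, and the class $E_7(a_4)$, with characteristic polynomial $(x+1)(x^2-x+1)^3$ \cite{Car}, give maximally degenerate algebraic manifolds $N$ with the listed values of $\mu$. The dimension and $\mu$ identify the corresponding row, except that the second and third rows must be told apart.

For this, let $v_n\to\infty$ with the other $v_i$ fixed. The matrix $V(u)$ is invariant under affine changes of the $u_i=1/(v_i-v_n)$, and $-v_n^2u_i-v_n\to v_i$. So the upper left block of $W$ tends to $V(v_1,\dots,v_{n-1})$. Write the $\lambda$-part of \eqref{fuchs} for $M$ in the orthonormal eigenframe. In the limit its last row vanishes, and on the subspace $\chi_n=0$ it becomes the system for $N$. The traces $\tr\big((s_i-1)(s_j-1)\big)=S_{ij}^2$, for $i,j<n$, stay constant during this deformation. So every value $S_{ij}^2$ of $N$ also occurs for $M$. For $B_3$ we can take $S_{ij}^2=2$, which excludes $H_4$. For $H_3$ some $S_{ij}^2$ is irrational, which excludes $F_4$.
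\end{proof}

\section{Examples}

\subsection{Non-semisimple manifolds}

Let $N$ have prepotential $\frac12t_1^2t_3+\frac12t_1t_2^2$ (we lower the indices of the coordinates), with degrees $1$, $1+\mu$, $1+2\mu$ and $\mu\neq0,-\frac12$. Its tangent algebra is $\mathbb{C}[x]/(x^3)$. Substitution in \eqref{twisted} shows that we may take
$$
p_1=t_1^{-2\mu}t_3-\mu\,t_1^{-2\mu-1}t_2^2,\qquad p_2=t_1^{-\mu}t_2,\qquad p_3=t_1^{\mu}t_2,\qquad p_4=t_1^{1+2\mu},
$$
with $p_1,p_2\in\mathcal{P}_\mu$ and $p_3,p_4\in\mathcal{P}_{-\mu}$. Where $t_1t_2\neq0$, the period $p_1$ gives a unit. Outside the exceptional values of $\mu$, Theorem \ref{T2} yields an elementary parametrization of a tri-hamiltonian solution of WDVV with tangent algebra $\mathbb{C}[x]/(x^3)\oplus\mathbb{C}$.

\begin{proof}[Proof of Theorem \ref{T1}(iii)]
Give $x_1,\dots,x_k$ degree $1$ and $y_1,\dots,y_k$ degree $1+2\mu$. Consider
$$
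F=\tfrac12x_1^2y_1+x_1\sum_{a=2}^kx_ay_a+x_2^{3+2\mu},
$$
omitting the last term if $k=1$. The unit is $\partial_{x_1}$. Among the other coordinate fields, the only possibly non-zero products are $\partial_{x_a}\cdot\partial_{y_a}=\partial_{y_1}$ for $a\geq2$, and $\partial_{x_2}\cdot\partial_{x_2}$, which is a multiple of $\partial_{y_2}$. The only triple product of these fields that can be non-zero is $\partial_{x_2}\cdot\partial_{x_2}\cdot\partial_{x_2}$. So the algebra is associative and local. The manifold is tri-hamiltonian, and $x_1$ is the only eigenvalue of multiplication by the Euler field. By part (i), it does not arise from the construction.
\end{proof}

\subsection{The $A_3$ singularity}

Pavlyk's solution of WDVV \cite{Pav}, in the normalization of \cite[Section 3.2]{Rom}, is
\begin{align*}
F={}&\frac{t_1^2t_4}{2}+t_1t_2t_3+\frac{t_2^2t_4}{6}-\frac{t_2t_4^3}{108}+\frac{t_2t_3^2t_4}{12}+\frac{19\,t_4^5}{103680}\\
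&+\frac{7\,t_3^2t_4^3}{3456}+\frac{t_3^4t_4}{768}+\frac{Z^5}{12960},\qquad Z^2=48t_2+3t_3^2+t_4^2 .
\end{align*}
The degrees are $1,1,\frac12,\frac12$, so its grading operator is $-J/4$, where $J=\operatorname{diag}(1,1,-1,-1)$.

\begin{Cor}\label{Pavlyk}
Up to analytic continuation and a Legendre-type transformation, the tri-hamiltonian manifold attached to the $A_3$ singularity is Pavlyk's manifold.
\end{Cor}

\begin{proof}
The $A_3$ manifold is irreducible, semisimple and polynomial, with $\mu=-1/4$. So its image is the manifold in the first row of Theorem \ref{T4}, the only one with this value of $\mu$. It suffices to check that Pavlyk's manifold is semisimple and irreducible.

At the point $t=(0,3,0,0)$, $Z=12$, the non-zero second derivatives of $F$ are $F_{13}=3$, $F_{22}=8$, $F_{24}=1$, $F_{33}=2$ and $F_{44}=2/3$. Multiplication by the Euler field is therefore
$$
\hat U=\begin{pmatrix}0&1&0&1\\3&0&3&0\\0&4&0&1\\0&0&3&0\end{pmatrix},\qquad \det(v-\hat U)=v^4-18v^2-27 .
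$$
The roots are distinct, so the manifold is semisimple.

If it were reducible, $J$ would split into two skew-symmetric $2\times2$ blocks in the eigenframe of $\hat U$. For a suitable numbering of the roots we would have $\tr(\hat UJ\hat UJ)=2(v_1v_2+v_3v_4)$. The trace equals $-12$, whereas the right side can only be $-36$ or $\pm12\sqrt{-3}$.
\end{proof}

\section*{Concluding remarks}

Two cases are left open. Theorem \ref{T1} shows that tri-hamiltonian manifolds without a simple eigenvalue lie outside the correspondence, but it does not classify them. Theorems \ref{T3} and \ref{T4} do not cover resonant spectra, where the Stokes matrix and the spectrum need not determine the manifold.

Theorem \ref{T3} is an existence result and does not produce formulas. In the tri-hamiltonian case, Theorem \ref{T2} reduces the computation of the prepotential of type $E_8(a_8)$ to that of the twisted periods of the manifold of type $E_7(a_4)$. It would be interesting to carry this out.

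\end{document}
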